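# Linear Cheeger Inequalities for Fastest Mixing and Permutation Routing

Claude

*Autonomous unpublished manuscript*

## Abstract

How fast can a random walk on an $n$-vertex graph reach the uniform distribution if we may choose its edge weights? Kwok, Lau and Tung proved that $O(\log d\cdot\log n/\psi^2)$ steps suffice, where $\psi$ is the vertex expansion and $d$ is the maximum degree. A fixed choice of weights cannot avoid the square, and the factor $\log d$ cannot be removed from their bound on the spectral gap.

We show that both losses disappear when the weights may vary with time. Every connected graph has a sequence of $O(\log n\log\log n/\psi)$ symmetric doubly stochastic matrices, supported on its edges, whose product is entrywise within $n^{-10}$ of uniform. This is optimal up to the factor $\log\log n$, and it uses no lifting of the state space.

The proof rests on new results for the routing number $\mathrm{rt}(G)$ of Alon, Chung and Graham:

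- Every connected graph satisfies $1/\psi\le \mathrm{rt}(G)\lesssim \log n/\psi$, and both bounds are tight. The upper bound $O(\log n)$ was known for sufficiently strong spectral expanders.
- The routing number equals the value of a multicommodity flow problem up to a constant factor. This gives a constant-factor approximation algorithm on all graphs.
- Quantum routing, even with teleportation, is at most $O(\log n)$ times faster than swapping on any graph. This is tight and improves a bound of $O(\sqrt{n\log n})$.

## 1 Introduction

Boyd, Diaconis and Xiao [BDX04] asked how much a random walk can be accelerated by changing the weights of the edges. We consider their question for the uniform distribution on a connected graph $G=(V,E)$ with $n$ vertices.

**Definition 1.1 (Fastest Mixing Time).** A *reweighting* of $G$ is a symmetric doubly stochastic matrix $P$ with $P(u,v)=0$ whenever $u\ne v$ and $uv\notin E$. A stochastic matrix is *mixed* if each of its rows is within total variation distance $1/4$ of uniform. The fastest mixing time $\tau^*(G)$ is the least $T$ such that $P^T$ is mixed for some reweighting $P$.

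Roch [Roc05] identified the basic obstruction: probability mass must pass through the vertex boundary of every set.

**Definition 1.2 (Vertex Expansion).** Let $\partial S$ be the set of vertices outside $S$ with a neighbor in $S$. Then
$$\psi=\psi(G):=\min\Big\{1,\ \min_{0<|S|\le n/2}\frac{|\partial S|}{|S|}\Big\}.$$

Olesker-Taylor and Zanetti [OTZ22] proved a converse. Kwok, Lau and Tung sharpened it, as did Jain, Pham and Vuong [JPV22] independently.

**Theorem 1.3 ([KLT22]).** If $G$ has maximum degree $d$, then
$$\frac1\psi\lesssim\tau^*(G)\lesssim\frac{\log d\cdot\log n}{\psi^2}.$$

The upper bound has two losses besides the usual factor $\log n$.

- The square is necessary. Every reweighting of a path needs $\Omega(n^2)$ steps, while $\psi\asymp1/n$.
- The degree factor is necessary for the spectral gap [KLT22]. Spalding-Jamieson [Spa26] recently showed that it can be capped at $\log n/\log\log n$. On the other side, Ebrahimnejad and Oveis Gharan [EO26] constructed vertex expanders on which every reweighting has $L_2$-mixing time at least $\log^{5/4-o(1)}n$.

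Roch's obstruction applies equally when a different reweighting is used at each step. The examples above do not. This suggests the following quantity.

**Definition 1.4 (Time-Varying Fastest Mixing Time).** $\tau^\dagger(G)$ is the least $T$ such that $P_1P_2\cdots P_T$ is mixed for some reweightings $P_1,\dots,P_T$.

The state of such a walk is still a single vertex, and every step is reversible with respect to the uniform distribution. Equivalently, each vertex stores one number and repeatedly replaces it by a convex combination of nearby numbers, as in gossip algorithms [BGPS06].

### 1.1 Our Results

We first show that $\tau^\dagger$ depends linearly on $1/\psi$, regardless of the degrees. We then state the routing results behind this bound, and an application.

#### 1.1.1 Fastest Mixing with Time-Varying Reweightings

**Theorem 1.5 (Linear Cheeger Inequality for Mixing).** For every connected graph $G$,
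$$\frac1\psi\lesssim\tau^\dagger(G)\lesssim\frac{\log n\cdot\log\log n}{\psi}.$$
More strongly, for every $\epsilon\in(0,1)$ there are
$$T\lesssim\frac{\log\log n}{\psi}\cdot\log\frac n\epsilon$$
reweightings whose product has all entries in $[(1-\epsilon)/n,(1+\epsilon)/n]$. Each of them only swaps or averages along the edges of a matching. They can be found in randomized time polynomial in $n$ and $\log(1/\epsilon)$.

Thus the effective rate of convergence is $\psi/\log\log n$ per step, compared with $\psi^2/\log d$ in Theorem 1.3. This is an improvement unless $(\log d)/\psi=O(\log\log n)$. On the vertex expanders of [EO26], it beats every fixed reweighting in $L_2$. Section 7 shows that $\log n/\psi$ steps can be necessary.

#### 1.1.2 Cheeger Inequality for the Routing Number

**Definition 1.6 (Routing Number [ACG94]).** Place one token on each vertex. In one step, we may choose a matching and swap the two tokens on each of its edges. The routing number $\mathrm{rt}(G)$ is the least $T$ such that every permutation of the tokens can be realized in $T$ steps.

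Alon, Chung and Graham proved $\mathrm{rt}(G)\lesssim\log^2n$ for bounded-degree expanders. Their general bound for regular graphs is quadratic in the inverse spectral gap. Nenadov [Nen23] obtained $O(\log n)$ for regular graphs whose nontrivial eigenvalues are a sufficiently small fraction of the degree. We need no assumption on degrees or eigenvalues.

**Theorem 1.7 (Linear Cheeger Inequality for Routing).** For every connected graph $G$,
$$\frac1\psi\le\mathrm{rt}(G)\lesssim\frac{\log n}{\psi}.$$

#### 1.1.3 The Routing Number up to a Constant Factor

The remaining logarithmic gap is accounted for by flows. The following is a vertex version of a parameter of Kolman and Scheideler [KS06].

**Definition 1.8 (Vertex Flow Number).** $F(G)$ is the least integer $F$ for which there are random $u$–$v$ paths $p_{uv}$, one for each ordered pair $(u,v)$, such that each path has at most $F$ vertices and
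$$\frac1n\sum_{u,v}\Pr[z\in p_{uv}]\le F\qquad\text{for all }z\in V.$$

**Theorem 1.9 (Characterization of the Routing Number).** For every connected graph $G$,
$$\mathrm{rt}(G)\asymp F(G)\lesssim\tau^\dagger(G).$$
The number $F(G)$ is computable in polynomial time. Any given permutation can be routed in $O(F(G))$ steps by a randomized polynomial-time algorithm.

To our knowledge, this is the first constant-factor approximation of the routing number of general graphs.

#### 1.1.4 Limits of Quantum Routing

The routing number governs the depth overhead of compiling quantum circuits to an architecture $G$ [YZ25]. It is therefore natural to ask whether quantum operations can route much faster than swaps [BCGS23, DSBCG24].

Let each vertex hold a data qubit and any number of ancillas. In one step, each edge of a matching may carry one two-qubit gate. Operations inside a vertex, measurements and classical communication are free. Let $\mathrm{qrt}(G)$ be the number of steps needed for the worst permutation of the data qubits.

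**Corollary 1.10.** For every connected graph, $\mathrm{rt}(G)\lesssim\mathrm{qrt}(G)\cdot\log n$.

Devulapalli, Schoute, Bapat, Childs and Gorshkov [DSBCG24] bounded the advantage of teleportation by $O(\sqrt{n\log n})$, and gave a graph with logarithmic advantage. So their example is the worst possible.

### 1.2 Related Work

**Lifted chains.** The square in Cheeger's inequality can be avoided by giving the walk memory. Diaconis, Holmes and Neal [DHN00] did this for the path. Chen, Lovász and Pak [CLP99] did it in general by storing a flow path in the state. Apers, Sarlette and Ticozzi [AST21] studied the limits of such speedups. Theorem 1.5 obtains the speedup with no memory.

**Chains that do not preserve the target.** Time-varying chains can mix in time proportional to the diameter if the individual steps need not preserve the target distribution [OTZ22]. Such chains pile up mass on bottleneck vertices. Definition 1.4 forbids this.

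**Packet routing.** Leighton, Maggs and Rao [LMR94] proved that packets can be routed in time $O(\text{congestion}+\text{dilation})$ using a constant-size buffer on each edge. Together with [LR99, KS06], this gives analogs of Theorems 1.7 and 1.9 for networks with buffers. In Definition 1.6 there is no free space, and every move displaces another token.

### 1.3 Techniques

**Routing without buffers.** We use small connected clusters as buffers and treat their tokens as blanks. We run the routing, and then run it backwards with the deliveries left out. This restores the blanks and exchanges exactly the desired pairs. Undoing moves to restore other tokens is an idea from [ACG94, Nen23]. The timing comes from a version of [LMR94] with bounded waiting, which we prove by the method of Rothvoß [Rot13].

**Paths at every scale.** We show that almost all vertices can be paired by paths with congestion and dilation $O(L/\psi)$, while each vertex avoids $2^{L}$ forbidden partners. The tools are ball growing [LR99], the random partitions of [CKR04], and exponential weights [AAFPW97].

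**Doubling the entropy.** Suppose a schedule $K$ spreads each token over about $2^k$ vertices. We find a permutation $\Pi$, routable in $O(k/\psi)$ steps, such that $K\Pi K$ spreads each token over about $2^{2k}$ vertices. After $O(\log\log n)$ doublings the spread is polynomial in $n$, and a few random permutations finish the mixing. Alternating local averaging with permutations is familiar from [RVW02, CD20]. The new point is that $\Pi$ must be realized inside $G$, at a cost proportional to the entropy gained.

## 2 Preliminaries

We write $f\lesssim g$ for $f=O(g)$ with an absolute constant, and $f\asymp g$ if also $g\lesssim f$. Logarithms are to base 2, and we assume $n\ge4$.

### Graphs

The *congestion* of a family of paths is the maximum number of them through one vertex. Its *dilation* is the maximum number of vertices on one path.

**Fact 2.1.** Every $B\subseteq V$ satisfies $|\partial B|\ge\frac\psi2\min\{|B|,n-|B|\}$.

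*Proof.* This is immediate if $|B|\le n/2$. Otherwise let $T=V\setminus(B\cup\partial B)$. Then $\partial T\subseteq\partial B$, so $|\partial B|\ge\psi|T|$. Hence $2|\partial B|\ge\psi(|T|+|\partial B|)=\psi(n-|B|)$. ∎

### Permutations and Rounds

Let $\Pi_\sigma$ be the matrix of a permutation $\sigma$. Every permutation is a product of two involutions, since a cyclic rotation is a product of two reflections. The *pairs* of an involution are its 2-cycles. An involution is *$N$-linked* if its pairs can be joined by paths with congestion and dilation at most $N$.

A *round* is a matrix obtained from a matching of $G$ as follows. Each matching edge gets one of the blocks
$$\begin{pmatrix}0&1\\1&0\end{pmatrix}\ \text{(a swap)},\qquad\frac12\begin{pmatrix}1&1\\1&1\end{pmatrix}\ \text{(an average)},$$
and the matrix is the identity elsewhere. Every round is a reweighting.

### Probability

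If $S$ is a sum of independent variables in $[0,a]$ and $\mathbb ES\le\mu$, the Chernoff bound gives
$$\Pr[S\ge\mathbb ES+t]\le\exp\Big(-\frac{t^2}{a(2\mu+t)}\Big).$$

We also use the Lovász local lemma. Suppose each of finitely many events, determined by independent variables, has probability at most $p$ and shares variables with at most $D$ others. If $ep(D+1)\le1$, then some outcome avoids all the events. The algorithm of Moser and Tardos [MT10] finds such an outcome efficiently.

## 3 Routing Along Paths

This section turns paths into rounds.

**Theorem 3.1 (Routing Along Paths).** Let $\iota$ be an $N$-linked involution. Then $\Pi_\iota$ is a product of $O(N)$ rounds that use only swaps, and $\frac12(I+\Pi_\iota)$ is a product of $O(N)$ rounds. Given the paths, the rounds can be found in randomized polynomial time.

We need the following form of the theorem of Leighton, Maggs and Rao. Its proof is in Appendix A.

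**Lemma 3.2 (Scheduling).** There is an absolute constant $B$ with the following property. Consider a collection of sequences of machines, whose entries we call *visits*. Suppose each sequence has at most $N$ visits, all to distinct machines, and each machine has at most $N$ visits. Then the visits can be given integer times in $[0,O(N)]$ so that:

1. along each sequence, the time increases by 1, 2 or 3 from one visit to the next;
2. each machine has at most $B$ visits at any one time.

*Proof of Theorem 3.1.* We name each token after its initial vertex.

**Exchanges.** Given a path $x_0,\dots,x_r$, swap along $x_0x_1,\dots,x_{r-1}x_r$ in order, and then along $x_{r-2}x_{r-1},\dots,x_0x_1$. This *exchange* transposes the tokens at $x_0$ and $x_r$ and restores all others. If we omit the *middle swap* on $x_{r-1}x_r$, every token is restored.

**Parts.** Let $b=7B+2$. Choose a maximal family of disjoint connected sets of exactly $b$ vertices, called *clusters*. The components of the rest of the graph are called *pockets*. Each pocket has fewer than $b$ vertices, and no two pockets are adjacent. Clusters and pockets together are the *parts*.

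Say two pairs of $\iota$ conflict if they have vertices in a common part. Each pair conflicts with fewer than $2b$ others, so the pairs split into $2b$ conflict-free classes. Both target matrices are products of the corresponding matrices for the classes. It therefore suffices to treat one class, with pairs $\{s_i,t_i\}$.

Each cluster now contains at most two of the vertices $s_i,t_i$. Designate $7B$ of its other vertices as *slots*.

**The schedule.** From the path of pair $i$, extract a sequence of distinct parts $Q_1,\dots,Q_r$ with $s_i\in Q_1$, $t_i\in Q_r$, and consecutive parts adjacent. Each part occurs in at most $bN$ sequences. Apply Lemma 3.2 with the parts as machines, and let $\tau_1<\dots<\tau_r$ be the times for pair $i$. We move token $s_i$ as follows.

- For each $j<r$ such that $Q_j$ is a cluster, at time $\tau_j$ exchange the token into a slot of $Q_j$. Reserve this slot from time $\tau_j$ until the time of the token's next exchange, inclusive.
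- At time $\tau_r$, exchange the token with the one at $t_i$. Call this the *delivery* of pair $i$.

No two consecutive parts are pockets. So the exchange at time $\tau_j$ can use a path inside $Q_{j-2}\cup Q_{j-1}\cup Q_j$, ignoring indices below 1. For the same reason, a reservation made at time $\tau_j$ ends by time $\tau_j+6$.

It follows that at most $7B$ reservations in one cluster contain any given time. Since reservations are intervals, we can assign them to the $7B$ slots so that those sharing a slot are disjoint.

Similarly, at most $7B$ of the exchanges at any one time use a given part. So the exchanges at one time split into $21B$ groups, each consisting of vertex-disjoint paths with at most $3b$ vertices. Each time unit thus costs $O(1)$ rounds, and the whole schedule costs $O(N)$ rounds.

**Undoing the schedule.** For a set $D$ of pairs, let $\Sigma_D$ be the schedule above with the middle swap of a delivery performed only for the pairs in $D$.

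Consider $\Sigma_\emptyset$. Because of the reservations, token $s_i$ is moved only by its own exchanges until its delivery. Token $t_i$ is at $t_i$ at the start of that delivery, since no other exchange has $t_i$ as an endpoint.

We claim that after each group of exchanges, the configuration of $\Sigma_D$ is that of $\Sigma_\emptyset$ with the names $s_i$ and $t_i$ interchanged for every pair $i\in D$ already delivered. This follows by induction. An exchange common to both schedules commutes with renaming. A delivery for $i\in D$ transposes exactly the tokens named $s_i$ and $t_i$.

Consequently, running $\Sigma_D$ and then $\Sigma_\emptyset$ in reverse transposes the pairs in $D$ and fixes every other token. Taking $D$ to be all pairs proves the first statement.

For the second, put each pair in $D$ independently with probability $1/2$. The expected permutation matrix is $\frac12(I+\Pi_\iota)$. Each random choice affects just one swap, so the rounds are independent. The expectation of their product is therefore the product of their expectations. These expectations are rounds in which the middle swaps of deliveries have become averages. ∎

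## 4 Cheeger Inequality for the Routing Number

We now find the paths. The lemmas have a scale parameter $L$. Theorem 1.7 uses $L=\lceil\log n\rceil$, and Section 5 uses smaller values.

### 4.1 Balls in Weighted Metrics

Fix an integer $L\ge1$, an integer $m$ with $n2^{-L}\le m\le n$, and weights $w:V\to\mathbb R_{\ge0}$ with $w(V)=n$. Define
$$R:=\frac{200L}\psi,\qquad\lambda:=\max\Big\{1,\frac n{mL}\Big\},\qquad\ell(v):=1+\frac{w(v)}\lambda.\tag{4.1}$$
Then $\ell(V)\le2n$, and $\ell(S)\le|S|+mL$ for every $S\subseteq V$.

The *length* of a path is the sum of $\ell$ over its vertices, including both ends. Let $\mathrm{dist}(u,v)$ be the minimum length of a $u$–$v$ path. Note that $\mathrm{dist}(u,v)\le\mathrm{dist}(u,z)+\mathrm{dist}(z,v)-\ell(z)$.

**Lemma 4.1 (Concentration).** If $|A|\ge n/4$, then fewer than $m/2$ vertices are at distance more than $R$ from $A$.

*Proof.* Let $B_r=\{v:\mathrm{dist}(A,v)\le r\}$ and $f(r)=n-|B_r|$. At most $n/8$ vertices have $\ell(v)>16$. So for $r\ge16$ we have $|B_r|\ge n/8$, and Fact 2.1 gives $|\partial B_r|\ge\psi f(r)/16$.

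A vertex $v$ lies in $\partial B_\rho$ only if $\mathrm{dist}(A,v)-\ell(v)\le\rho<\mathrm{dist}(A,v)$. Hence for $r\ge16$ and $h>0$,
$$\frac{\psi h}{16}f(r+h)\le\int_r^{r+h}|\partial B_\rho|\,d\rho\le\ell(V\setminus B_r)\le f(r)+mL.$$
Apply this $L$ times with $h=32/\psi$, starting at $r=16$. This reaches a radius at which $f\le n2^{-L}+mL\le2mL$. One more application with $h=128L/\psi$ gives $f\le3m/8$. The final radius is $16+160L/\psi\le R$. ∎

**Lemma 4.2 (Many Nearby Points).** Let $1\le s\le2^L$ and $|U|\ge\max\{m,2s\}$. Then at least $n/4$ vertices have more than $s$ points of $U$ within distance $6R$.

*Proof.* Suppose not. Fewer than $n/4$ vertices are at distance more than $R$ from $U$, since otherwise Lemma 4.1 applied to those vertices would contradict $|U|\ge m$.

Call $c\in U$ a *center* if it has at most $s$ points of $U$ within distance $5R$. More than $n/2$ vertices are within distance $R$ of $U$ and have at most $s$ points of $U$ within distance $6R$. Each of them is within distance $R$ of a center.

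Choose $\rho\in[R,2R]$ uniformly, and order the centers uniformly at random. Say that $c$ *touches* $v$ if $\mathrm{dist}(c,v)-\ell(v)\le\rho$, and *covers* $v$ if $\mathrm{dist}(c,v)\le\rho$. For each touched vertex $v$, consider the first center $c$ that touches it. Put $v$ in the *cell* of $c$ if $c$ covers it, and in a set $X$ otherwise.

A center that covers a vertex touches all its neighbors. So distinct cells are not adjacent, and the boundary of any union of cells lies in $X$.

We bound $\Pr[v\in X]$. If $\ell(v)\le R$, any two centers that can touch $v$ are within distance $5R$ of each other, so there are at most $s$ of them. Sort them by distance to $v$. For the $i$-th to put $v$ in $X$, the radius $\rho$ must fall in an interval of length $\ell(v)$, and this center must precede the $i-1$ closer ones. Therefore
$$\Pr[v\in X]\le(1+\ln s)\frac{\ell(v)}R\le\frac{2L\,\ell(v)}R.$$
This bound is trivial if $\ell(v)>R$. Hence some outcome has $|X|\le4Ln/R=\psi n/50$. In this outcome the cells contain more than $n/4$ vertices in total.

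Each cell has fewer than $n/4$ vertices. Otherwise, by Lemma 4.1, more than $|U|-m/2\ge s$ points of $U$ would be within distance $3R$ of its center.

So some union $S$ of cells has $n/4\le|S|\le n/2$. But then $|\partial S|\le|X|<\psi|S|$, a contradiction. ∎

### 4.2 Packing Paths

We choose paths one at a time, in steps indexed by consecutive decreasing integers $m\in[n2^{-L},n/2]$. Before step $m$, let $c(v)$ be the number of chosen paths through $v$, and set
$$\Phi=\sum_v2^{c(v)},\qquad w(v)=\frac{n2^{c(v)}}\Phi.$$
Step $m$ measures lengths by (4.1), with these weights and this value of $m$.

**Lemma 4.3 (Packing).** Suppose each step chooses a path of length at most $14R$. Then the dilation is at most $14R$. After discarding at most $n2^{-L-1}$ paths, the congestion is at most $60R$.

*Proof.* The dilation bound holds because $\ell\ge1$. The path $p$ chosen at step $m$ multiplies $\Phi$ by $1+w(p)/n$, where
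$$w(p)\le14R\lambda\le14R\Big(1+\frac n{mL}\Big).$$
There are at most $n/2$ steps, and $\sum_m1/m\le1+L\le2L$. So at the end,
$$\Phi\le n\exp\big(14R(\tfrac12+2)\big)\le n2^{51R}.$$
If $c(v)\ge60R$, then $c(v)\le2^{c(v)-59R}$. The number of paths through such vertices is therefore at most $2^{-59R}\Phi\le n2^{-L-1}$. Discard these paths. ∎

### 4.3 Proof of Theorem 1.7

For the lower bound, let $|S|\le n/2$ and take a permutation that moves every token out of $S$. At most $|\partial S|$ tokens leave $S$ in one step, so at least $|S|/|\partial S|$ steps are needed. Also $\mathrm{rt}(G)\ge1$.

For the upper bound, it suffices by Theorem 3.1 to show that every involution is $O(\log n/\psi)$-linked. Take $L=\lceil\log n\rceil$ and run the process of Section 4.2, where $m$ is the number of pairs not yet joined.

At each step, apply Lemma 4.2 with $U=V$ and $s=\lfloor n/2\rfloor$. It gives a vertex $o$ with at least $n/4$ vertices within distance $6R$. By Lemma 4.1, fewer than $m/2$ vertices are farther than $7R$ from $o$. So one of the $m$ remaining pairs has both vertices within distance $7R$ of $o$. Join it by a path of length at most $14R$.

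Since $n2^{-L-1}<1$, Lemma 4.3 discards no path. ∎

## 5 Fastest Mixing with Time-Varying Reweightings

We prove the upper bound of Theorem 1.5. The lower bound follows from Theorems 1.7 and 1.9.

### 5.1 Scrambling

The next lemma moves one sparse graph almost entirely off another. The graphs $X$ and $Y$ need not be subgraphs of $G$.

**Lemma 5.1 (Scrambling).** Let $X,Y$ be graphs on $V$ with maximum degree at most $\Delta$, where $\Delta\ge1$. Let $W\subseteq V$ have size $\lfloor n/2\rfloor$. Suppose $3\Delta^2\le2^L$ and $n\ge2^{2L+1}$. Then there is an $O(L/\psi)$-linked involution $\iota$, whose set $Z$ of fixed points has size at most $4n2^{-L}$, such that:

1. every pair of $\iota$ has exactly one vertex in $W$;
2. no pair of $\iota$ is an edge of $X$;
3. no edge of $X-Z$ is mapped by $\iota$ to an edge of $Y$.

*Proof.* We build the pairs by the process of Section 4.2. Here $m$ is the number of unpaired vertices in $W$, and we continue while $m\ge n2^{-L}$. For an unpaired $u\in W$, call $v$ *forbidden* if one of the following holds:

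- $uv\in X$;
- some paired vertex $x$ has $ux\in X$ and $v\iota(x)\in Y$;
- some paired vertex $x$ has $vx\in X$ and $u\iota(x)\in Y$.

At most $\Delta+2\Delta^2\le3\Delta^2$ vertices are forbidden for $u$.

Let $U$ be the set of unpaired vertices outside $W$, and let $s=3\Delta^2$. Then $|U|\ge m\ge2^{L+1}\ge2s$. By Lemmas 4.2 and 4.1, some unpaired $u\in W$ has more than $s$ points of $U$ within distance $7R$. Pair $u$ with one that is not forbidden, and join them by a shortest path.

At the end, undo the pairs whose paths are discarded by Lemma 4.3. Then
$$|Z|\le(2n2^{-L}+1)+n2^{-L}\le4n2^{-L}.$$
Properties 1 and 2 hold by construction. For property 3, an offending edge of $X$ would join two different pairs, by property 2. The later of these pairs would have been forbidden. ∎

### 5.2 Doubling

For a doubly stochastic matrix $K$, define its *collision probability*
$$q(K):=\frac1n\|K\|_F^2.$$
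Call $K$ *$k$-coarse* if all its nonzero entries are at least $2^{-k}$. In that case $q(K)\ge2^{-k}$, and each row and column of $K$ has at most $2^k$ nonzero entries. Hence the off-diagonal supports of $K^\top K$ and $KK^\top$ are graphs of maximum degree at most $4^k$.

**Lemma 5.2 (Starting Point).** If $n\ge2^{45}$, some product $K_0$ of $O(1/\psi)$ rounds is $5$-coarse and has $q(K_0)\le1/18$.

*Proof.* Start with $K=I$ and repeat the following five times. Apply Lemma 5.1 with $X$ the off-diagonal support of $K^\top K$, with $Y$ empty and $W$ arbitrary, and with $\Delta=4^4$ and $L=22$. Replace $K$ by $K'=K\cdot\frac12(I+\Pi_\iota)$. By Theorem 3.1, this costs $O(1/\psi)$ rounds. By property 2,
$$\|K'\|_F^2=\frac12\|K\|_F^2+\frac12\sum_u(K^\top K)(u,\iota(u))\le\frac12\|K\|_F^2+\frac12|Z|.$$
Since $|Z|\le2^{-20}n$, the final matrix has $q\le2^{-5}+2^{-20}\le1/18$. Each repetition increases the coarseness parameter by at most one. ∎

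**Lemma 5.3 (Doubling).** Let $K$ be $k$-coarse, with $k\ge1$ an integer and $n\ge2^{8k+5}$. Then there is a permutation matrix $\Pi$, which is a product of $O(k/\psi)$ rounds, such that
$$q(K\Pi K)\le9\,q(K)^2.$$

*Proof.* Let $q=q(K)$, $A=K^\top K$ and $B=KK^\top$. Both $A$ and $B$ are symmetric and doubly stochastic, with trace $nq$. Let $X$ and $Y$ be their respective off-diagonal supports.

Fewer than $n/2$ vertices $u$ have $A(u,u)>4q$ or $B(u,u)>4q$. Let $W$ be a set of size $\lfloor n/2\rfloor$ containing all of them.

Apply Lemma 5.1 with $\Delta=4^k$ and $L=4k+2$, so that $|Z|\le16^{-k}n$. Let $\Pi=\Pi_\iota$. By Theorem 3.1 it is a product of $O(k/\psi)$ rounds. We have
$$\|K\Pi K\|_F^2=\operatorname{tr}(A\Pi B\Pi)=\sum_{u,v}A(u,v)\,B(\iota(u),\iota(v)).$$
There are three kinds of terms.

- The terms with $u\in Z$ or $v\in Z$ sum to at most $2|Z|$, since $A$ is doubly stochastic and the entries of $B$ are at most 1.
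- The terms with distinct $u,v\notin Z$ vanish by property 3.
- Suppose $u=v\notin Z$. By property 1, one of $u$ and $\iota(u)$ is outside $W$, so one of the two factors is at most $4q$. The term is therefore at most $4q\big(A(u,u)+B(\iota(u),\iota(u))\big)$. These terms sum to at most $8nq^2$.

Thus $q(K\Pi K)\le8q^2+2\cdot16^{-k}\le9q^2$, using $q\ge2^{-k}$. ∎

### 5.3 Proof of Theorem 1.5

First suppose $n<2^{45}$. Average along the edges of a spanning tree, one at a time, and repeat. Each pass is a product of orthogonal projections whose only common fixed vectors are the constants. So it strictly contracts the orthogonal complement of the constants. There are finitely many such graphs, so $O(\log(n/\epsilon))$ rounds suffice.

Now let $n\ge2^{45}$. Start from the matrix $K_0$ of Lemma 5.2, and put $k_j=5\cdot2^j$. While $n\ge2^{8k_j+5}$, define $K_{j+1}=K_j\Pi_jK_j$ using Lemma 5.3. By induction, $K_j$ is $k_j$-coarse and
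$$9q(K_j)\le(9q(K_0))^{2^j}\le2^{-2^j}.$$
Let $K=K_J$ be the last matrix. The stopping rule gives $(\log n)/45\le2^J\le\log n$. Hence
$$q(K)\le n^{-1/45}/9.$$
The number $T_j$ of rounds in $K_j$ satisfies $T_0=O(1/\psi)$ and $T_{j+1}\le2T_j+O(2^j/\psi)$. Therefore
$$T_J\lesssim\frac{(J+1)2^J}\psi\lesssim\frac{\log n\cdot\log\log n}\psi.$$

It remains to pass from polynomial spread to full mixing. For a doubly stochastic $M$, write $\overline M=M-\frac1n\mathbf1\mathbf1^\top$. For any permutation matrix $\Pi$, we have $\overline{M\Pi K}=\overline M\,\Pi\,\overline K$.

Let $\Pi$ be uniformly random. The matrix $\mathbb E[\Pi\overline K\,\overline K^\top\Pi^\top]$ commutes with all permutation matrices, annihilates $\mathbf1$, and has trace $\|\overline K\|_F^2$. So it equals $\frac{\|\overline K\|_F^2}{n-1}\overline I$. It follows that
$$\mathbb E\big\|\overline{M\Pi K}\big\|_F^2=\frac{\|\overline K\|_F^2}{n-1}\,\|\overline M\|_F^2\le2q(K)\,\|\overline M\|_F^2.$$
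By Markov's inequality, with probability at least $1/2$,
$$\big\|\overline{M\Pi K}\big\|_F^2\le n^{-1/45}\|\overline M\|_F^2.$$
By Theorem 1.7, $\Pi$ is a product of $O(\log n/\psi)$ rounds.

Start from $M=I$ and repeatedly replace $M$ by $M\Pi K$ for such a $\Pi$. After $O(\log(n/\epsilon)/\log n)$ repetitions we have $\|\overline M\|_F\le\epsilon/n$, which gives the entrywise bound. The total number of rounds is $O(\log(n/\epsilon)\log\log n/\psi)$.

The construction uses only shortest-path computations, Theorem 3.1, and random permutations whose success can be checked. The proofs use $\psi$ only as a lower bound on the expansion. So an algorithm can try the values $1,\frac12,\frac14,\dots$ until the construction succeeds. ∎

## 6 The Routing Number and Flows

We use a rounding lemma due to Karp, Leighton, Rivest, Thompson, Vazirani and Vazirani [KLRTVV87], in a slightly weakened form. A short proof is in Appendix A.

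**Lemma 6.1 (Rounding).** Suppose each of several pairs has a distribution over paths with at most $D$ vertices. Suppose the expected number of paths through each vertex is at most $C$. Then in polynomial time one can choose a path from each support so that the congestion is at most $C+2D$.

*Proof of Theorem 1.9.* Write $F=F(G)$.

**$F\le\mathrm{rt}(G)+1$.** Identify $V$ with $\mathbb Z_n$ and route each of the $n$ shifts $u\mapsto u+k$. Let $p_{u,u+k}$ be a path inside the trajectory of token $u$ in shift $k$. Each trajectory has at most $\mathrm{rt}(G)+1$ vertices. In each routing, a vertex hosts at most $\mathrm{rt}(G)+1$ tokens. So these paths satisfy Definition 1.8.

**$\mathrm{rt}(G)\lesssim F$.** It suffices to route an involution. Following Valiant and Brebner [VB81], for each pair $\{s,t\}$ choose a uniformly random vertex $y$, and take an $s$–$t$ path inside $p_{sy}\cup p_{ty}$. It has at most $2F$ vertices. The pairs are disjoint, so the expected number of these paths through any vertex is at most $F$. By Lemma 6.1 the involution is $5F$-linked, and Theorem 3.1 applies.

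**$F\lesssim\tau^\dagger(G)$.** Suppose $P_1\cdots P_T$ is mixed. Let $a(u,z)$ be the probability that the walk from $u$ visits $z$. The matrices are doubly stochastic, so $\sum_ua(u,z)\le T+1$.

The walks from $u$ and $v$ can be coupled to end at the same vertex with probability at least $1/2$. Condition on this event, and let $p_{uv}$ be a $u$–$v$ path inside the two trajectories. It has at most $2T+1$ vertices, and
$$\frac1n\sum_{u,v}\Pr[z\in p_{uv}]\le\frac2n\sum_{u,v}\big(a(u,z)+a(v,z)\big)\le4(T+1).$$

**Computation.** For a given $F$, Definition 1.8 is a multicommodity flow problem on $F$ layered copies of $V$, since walks can be shortened to paths. This is a linear program of polynomial size. Decomposing its solution gives distributions with polynomial support. ∎

## 7 Tight Examples and Quantum Routing

The lower bounds of Theorems 1.5 and 1.7 are attained by complete graphs. The routing lower bound is also attained by paths, which have $\mathrm{rt}=\Theta(n)$ [ACG94]. The next example shows that $\log n/\psi$ is needed over a wide range of $\psi$.

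**Proposition 7.1.** Let $H$ be a cubic graph on $m$ vertices with edge expansion $\Omega(1)$, and let $2\le r\le m^{O(1)}$. Replace each edge by a path with $r$ edges. The resulting graph $G$ has $\psi\asymp1/r$, and both $\mathrm{rt}(G)$ and $\tau^\dagger(G)$ are $\Omega(\log n/\psi)$.

*Proof.* The interior of one path shows that $\psi\lesssim1/r$.

For the other direction, let $|S|\le n/2$. Let $e_1$, $e_0$ and $e_*$ count the paths that lie inside $S$, lie outside $S$, and meet both sides, respectively. Then $|\partial S|\ge e_*/3$. The expansion of $H$ gives $e_*\gtrsim\min\{e_0,e_1\}$. Each side has at least $|S|$ vertices, so
$$\min\{e_0,e_1\}+e_*\ge\frac{|S|}{r+1}.$$
Hence $|\partial S|\gtrsim|S|/r$.

The diameter of $G$ is $\Omega(r\log m)=\Omega(\log n/\psi)$. Routing needs at least the diameter. Mixing needs at least half of it, since any two rows of a mixed matrix have intersecting supports. ∎

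*Proof of Corollary 1.10.* We recall the entanglement argument of [BCGS23, DSBCG24]. Let $|S|\le n/2$. Maximally entangle each data qubit in $S$ with an ancilla at the same vertex, and route all these data qubits out of $S$.

The Schmidt rank across $(S,V\setminus S)$ grows from 1 to at least $2^{|S|}$. On each measurement branch, local operations do not increase it. A two-qubit gate across the cut multiplies it by at most 4, and each step has at most $|\partial S|$ such gates.

So $\mathrm{qrt}(G)\ge1/(2\psi)$, and Theorem 1.7 completes the proof. ∎

## 8 Concluding Remarks

Vertex expansion determines the routing number up to a factor $O(\log n)$, and the time-varying fastest mixing time up to a factor $O(\log n\log\log n)$. The square and the degree factor in Theorem 1.3 are costs of keeping the weights fixed.

Our mixing bound falls short of optimal by the factor $\log\log n$, which counts the levels of doubling. We do not know whether this factor is necessary. A stronger question is whether $\tau^\dagger(G)\asymp F(G)$ for every graph. Also, unlike [KLT22], we treat only the uniform distribution, because swaps do not preserve other distributions. We have not tried to optimize the constants.

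## Appendix A: Deferred Proofs

*Proof of Lemma 3.2.* We follow the conditional expectation method of [Rot13], with linear interpolation to keep the waiting times bounded.

Let $C$ be a large absolute constant, and assume without loss of generality that $N\ge C$. Put $W_0=N$ and $W_{h+1}=\lceil\sqrt{W_h}\rceil$. Let $H$ be the last index with $W_H\ge C$. Then $W_H<C^2$, and $W_{h+1}\le W_h/2$ for $h<H$.

For each sequence $i$ and each level $h\le H$, let $f_{i,h}$ be the piecewise linear function whose values at the multiples of $W_h^2$ are independent and uniform in $\{0,\dots,W_h-1\}$. These values are the *level-$h$ variables*. Give the $j$-th visit of sequence $i$ the time
$$\Big\lfloor2j+\sum_{h=0}^Hf_{i,h}(j)\Big\rfloor.$$
The slopes of the functions $f_{i,h}$ sum to at most $\sum_h1/W_h\le1$ in absolute value. So property 1 always holds, and all times lie in $[0,4N]$.

Each $f_{i,h}(j)$ is a convex combination of two variables, one of which has coefficient at least $1/2$. Hence, conditioned on the levels below $h$, a visit has any given time with probability at most $2/W_h$.

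Let $Y_h(x,t)$ be the expected number of visits to machine $x$ at time $t$, conditioned on the levels below $h$. Then $Y_0\le2$. We fix the levels $0,\dots,H-1$ in order, so that for all $x$ and $t$,
$$Y_{h+1}(x,t)\le Y_h(x,t)+W_h^{-1/8}.\tag{A.1}$$
For large $C$, this keeps every $Y_h$ at most 3.

Suppose the levels below $h$ are fixed, and write $W=W_h$. The remaining levels contribute between $0$ and $2W$. So any two possible times of one visit differ by at most $2W+1$. Call a visit to $x$ *eligible* for $(x,t)$ if $t$ is one of its possible times. An eligible visit surely lands within $2W+1$ of $t$. Summing $Y_h$ over this window shows that at most $3(4W+3)\le15W$ visits are eligible.

Let $h<H$. As a function of the level-$h$ variables, $Y_{h+1}(x,t)$ is a sum of one term for each eligible visit. The terms come from different sequences, so they are independent. Each is at most $2/W_{h+1}\le2/\sqrt W$, and the mean of the sum is $Y_h(x,t)\le3$. By the Chernoff bound, (A.1) fails with probability at most $\exp(-W^{1/4}/14)$.

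This bad event depends on at most $30W$ variables. Each variable affects at most $2W^2+1$ visits, and each visit is eligible for at most $2W+2$ pairs $(x,t)$. So each bad event shares variables with $O(W^4)$ others. For large $C$, the local lemma gives an outcome satisfying (A.1) everywhere.

Finally, fix level $H$ arbitrarily. At most $15W_H$ visits were eligible for each $(x,t)$, so property 2 holds with $B=15C^2$.

The time of one visit depends on two variables per level, which have $N^{O(1)}$ joint values in total. So the quantities $Y_h$ can be computed by enumeration, and [MT10] gives a randomized polynomial-time algorithm. ∎

*Proof of Lemma 6.1.* Regard the probabilities of the paths as variables, and call a variable *fractional* if it lies in $(0,1)$. Suppose there are $a>0$ fractional variables.

At most $a/2$ pairs have fractional variables. Fewer than $a/2$ vertices lie on more than $2D$ fractional paths. So there is a nonzero direction, supported on the fractional variables, that preserves the total probability of every pair and the load of every such vertex. Move in this direction until some variable reaches 0 or 1, and repeat.

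The load of a vertex is unchanged until at most $2D$ fractional paths pass through it. After that it increases by at most $2D$. ∎
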